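\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\Sym}{{\mathrm{Sym}}}
\newcommand{\diag}{{\mathrm{diag}}}
\newcommand{\hgt}{{\mathrm{ht}}}
\newcommand{\meas}{{\mathrm{meas}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Cubic exponential sums]{Quadratic uniformity of cubic exponential sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11L05; 11L07; Secondary 11B30; 37A17}
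\keywords{cubic exponential sums, horizontal randomness, nilsequences, theta series}

\begin{abstract}
We study the normalized complete exponential sums of an integral cubic polynomial as a sequence indexed by the modulus. We prove that the correlation of this sequence up to $X$ with any quadratic phase, or with any smooth nilsequence of degree two, is $O(X^{5/6+\varepsilon})$. The exponent is best possible, and a power saving persists in every interval of length $X^{2/3+\varepsilon}$. We also obtain a power saving for correlations of Chowla type, on average over one shift in a range of length $X^{1/3+\varepsilon}$. When the critical points of the polynomial are distinct, we show that the Gowers $U^3$-norm of the sequence decays faster than any power of $\log X$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The horizontal randomness problem}
In \cite{ESS}, El Abdalaoui, Shparlinski and Steiner asked whether Kloosterman sums, regarded as a sequence indexed by the modulus, satisfy analogues of the conjectures of Sarnak and Chowla for the M\"obius function. They call this horizontal randomness, and they single out the question of obtaining power savings. We will study this question for cubic exponential sums (Birch sums). Throughout the paper $e(z)=\exp(2\pi iz)$,
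$$f(x)=ax^3+a_2x^2+a_1x+a_0\in\BZ[x],\qquad a\neq0,$$
is a fixed polynomial, and
$$B(c)=\frac1{\sqrt c}\sum_{x\bmod c}e\Big(\frac{f(x)}c\Big),\qquad c\geq1.$$
The letters $X,Y,H$ denote positive integers. Unless we say otherwise, implied constants may depend on $f$ and on $\varepsilon>0$.

We call $f$ \emph{non-degenerate} if $f'$ has distinct roots. For such $f$, Weil's bound for prime moduli and the stationary phase evaluation for prime powers (\cite[Chapter 11 and \S12.3]{IK}) give
\begin{equation}\label{weil}
B(c)\ll\sigma_0(c),
\end{equation}
where $\sigma_0$ is the divisor function. The sums $B(c)$ are close relatives of Kloosterman sums: by \cite{DI}, for large primes $p\equiv1\pmod 3$ and non-degenerate $f$, the sum $B(p)$ is a normalized Kloosterman sum with a cubic character, up to a factor of modulus one. For these sums the question of \cite{ESS} reads as follows.

\begin{prob}\label{problem}
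Save a power of $X$ in
\begin{enumerate}
\item the sums $\sum_{c\leq X}B(c)w(c)$, where $w$ is a bounded sequence of low complexity;
\item the correlations $\sum_{c\leq X}B(c+h)B(c+h_1)\cdots B(c+h_k)$, where $h\neq h_1,\dots,h_k$.
\end{enumerate}
\end{prob}

Let us recall what is known. Estimates for the absolute values of complete sums, as in \cite{FM,KS}, save at most a power of $\log X$. For Kloosterman sums, the Kuznetsov formula settles Part (1) for periodic $w$; see \cite{St} and the references there. For cubic sums, Patterson conjectured that
\begin{equation}\label{patterson}
\sum_{c\leq X}\sqrt c\,B(c)\sim k(f)X^{4/3},
\end{equation}
and he proved this, with $k(f)>0$, for $f=ax^3$ (see \cite{P}). The analogue over the Eisenstein integers was studied with cubic metaplectic forms by Livn\'e and Patterson \cite{LP} and by Louvel \cite{Lo}. The recent preprint \cite{Cub} contains a smoothed form of \eqref{patterson} over $\BQ$ for $f=x^3-3x$, along with results on sign changes. We are not aware of an earlier power saving for $\sum B(c)e(\beta c)$ that is uniform in $\beta$, or of any power saving in Part (2).

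We will solve Part (1) of Problem \ref{problem} for nilsequences of degree two, with the best possible exponent. We will solve Part (2) after a short average over the single shift $h$.

\subsection{Correlation with quadratic phases}

\begin{defn}
A quadratic phase with $d\geq0$ brackets is a sequence
$$w(c)=e\big(Q(c,\lfloor\gamma_1c+\theta_1\rfloor,\dots,\lfloor\gamma_dc+\theta_d\rfloor)\big),$$
where $\gamma_i,\theta_i\in\BR$ and $Q$ is a real polynomial of degree at most two.
\end{defn}

Our first theorem needs no Diophantine condition on $\gamma_i$, $\theta_i$ or $Q$.

\begin{thm}\label{main 1}
For every $\varepsilon>0$ there is a constant $A=A(f,\varepsilon)$ such that, for all $Y\leq X$ and all quadratic phases $w$ with $d$ brackets,
$$\Big|\sum_{X<c\leq X+Y}B(c)w(c)\Big|\leq\exp\big(A(d+1)^3\big)\,Y^{1/2}X^{1/3+\varepsilon}.$$
\end{thm}

For fixed $d$, this saves a power of $X$ as soon as $Y\geq X^{2/3+\delta}$ with $\delta>0$. The terminology of the next statement is recalled in Section \ref{sec nil}.

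\begin{cor}\label{cor nil}
\begin{enumerate}
\item Uniformly in $\alpha,\beta\in\BR$, we have
$$\sum_{c\leq X}B(c)e(\alpha c^2+\beta c)\ll X^{5/6+\varepsilon}.$$
\item Let $F$ be a smooth function on a nilmanifold $G/\Gamma$ of degree two. Uniformly in the polynomial sequence $g$, we have
$$\sum_{c\leq X}B(c)F(g(c)\Gamma)\ll_{G/\Gamma,F}X^{5/6+\varepsilon}.$$
\end{enumerate}
\end{cor}

\begin{rmk}
The exponent $5/6$ cannot be lowered. Indeed, for $f=ax^3$, Patterson's theorem and partial summation show that $\sum_{c\leq X}B(c)$ is asymptotic to a positive multiple of $X^{5/6}$.
\end{rmk}

\subsection{Shifted correlations and the Gowers norm}
The second theorem allows an arbitrary test sequence, at the cost of an average over shifts.

\begin{thm}\label{main 2}
For all $H\leq X$ and all complex numbers $w(1),\dots,w(X)$, we have
$$\sum_{h=1}^H\Big|\sum_{c\leq X}B(c+h)w(c)\Big|^2\ll X^{7/6+\varepsilon}H^{1/2}\sum_{c\leq X}|w(c)|^2.$$
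\end{thm}

Take for $w$ a product of shifts of $B$, or the characteristic function of the primes. Then \eqref{weil} and Cauchy's inequality give the following corollary. It saves a power of $X$ when $H\geq X^{1/3+\delta}$.

\begin{cor}
Let $H\leq X$.
\begin{enumerate}
\item If $f$ is non-degenerate, then for all integers $0\leq h_1,\dots,h_k\leq X$, not necessarily distinct,
$$\frac1H\sum_{h=1}^H\Big|\sum_{c\leq X}B(c+h)B(c+h_1)\cdots B(c+h_k)\Big|\ll_kX^{1+\varepsilon}\Big(\frac{X^{1/3}}H\Big)^{1/4}.$$
\item For every $f$, with $p$ running over the primes,
$$\frac1H\sum_{h=1}^H\Big|\sum_{p\leq X}B(p+h)\Big|\ll X^{1+\varepsilon}\Big(\frac{X^{1/3}}H\Big)^{1/4}.$$
\end{enumerate}
\end{cor}

The explicit dependence on $d$ in Theorem \ref{main 1} leads to our last result.

\begin{thm}\label{main 3}
There is an absolute constant $\kappa>0$ with the following property. If $f$ is non-degenerate and $X^{2/3+\varepsilon}\leq Y\leq X$, then
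$$\|B(X+\cdot)\|_{U^3[Y]}\ll\exp(-(\log X)^\kappa).$$
\end{thm}

\begin{rmk}
We obtain nothing for phases of degree three or more, or for an individual shift $h$. The method also does not apply to the classical Kloosterman sums, for which the question of \cite{ESS} was originally formulated.
\end{rmk}

\subsection{The method}
We first write $B(c)$, for $X\leq c\leq 2X$, as $X^{1/6}$ times an average over $t\in[0,1]$ of theta series whose phase is a quadratic polynomial in the \emph{pair} $(c,x)$. This is the one-variable case of the unfolding of a theta series against a unipotent period, which Mao and Rallis \cite{MR} carried out for cubic norm forms (see also \cite[\S4.1 and \S5.1]{MWZ}). The modulus is now one of the variables of a quadratic form. Multiplying by a quadratic phase and summing over $c$ therefore gives another theta series, so we do not need a spectral expansion that is compatible with the twist.

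As in the work of Buterus, G\"otze, Hille and Margulis \cite{BGHM}, we bound a theta series by the square root of the height of a lattice. Here the lattice consists essentially of cubic polynomials, on which $t$ acts by translation, and the twist only moves the starting point of the orbit. We estimate the average height by the method of Eskin, Margulis and Mozes \cite{EMM}. The exponent $1/2$ is exactly the critical one for the representation $\Sym^4\subset\wedge^2\Sym^3$ of $\SL_2$, and this is why only a factor $X^\varepsilon$ is lost.

\subsection{Organization of the paper}
Section \ref{sec height} contains the estimates for heights of lattices. In Section \ref{sec theta}, we bound theta series by heights and express $B(c)$ through theta series. Theorem \ref{main 1} is proved in Section \ref{sec phases} and Theorem \ref{main 2} in Section \ref{sec shifts}. In Section \ref{sec nil}, we pass to nilsequences and prove Corollary \ref{cor nil} and Theorem \ref{main 3}.

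\section{Heights of lattices along unipotent orbits}\label{sec height}
We will first prove a general bound for the average height along an expanding orbit, and then verify its hypotheses in three cases.

\subsection{The general estimate}
Let $V$ be a Euclidean space, and give its exterior powers the induced norms. For a discrete subgroup $\Delta\subset V$ with basis $v_1,\dots,v_k$, put $|\Delta|=|v_1\wedge\dots\wedge v_k|$, with $|\{0\}|=1$. The height of a lattice $\Lambda\subset V$ is
$$\hgt(\Lambda)=\max_{\Delta\subset\Lambda}|\Delta|^{-1}\geq1.$$
When $V=V_0\oplus W$ is an orthogonal sum, we extend every $g\in\GL(V_0)$ by the identity on $W$. Then
\begin{equation}\label{distortion}
|gv|\leq\max(1,\|g\|)^{\dim V_0}|v|,\qquad v\in\wedge^kV.
\end{equation}
In particular, if $g$ and $g^{-1}$ are bounded, then $g$ changes heights by a bounded factor that does not depend on $W$.

\begin{defn}\label{admissible}
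Let $V_0$ be a Euclidean space, let $b(T)=\diag(T^{k_1},T^{k_2},\dots)$ in some basis of $V_0$, with $k_i\in\BZ$, and let $u:\BR^r\to\SL(V_0)$ be a continuous homomorphism. We call $(V_0,b,u)$ admissible if there is a continuous homomorphism $u_\infty:\BR^r\to\SL(V_0)$ with the following two properties.
\begin{enumerate}
\item For $T\geq1$ and $\tau\in[0,1]^r$, we have $b(T)u(\tau/T^2)b(T)^{-1}=u_\infty(\tau)+O(1/T)$.
\item For all $R\geq1$, all $k$ and all non-zero $v\in\wedge^kV_0$, we have
\begin{equation}\label{vector bound}
\int_{[0,1]^r}|b(R)u_\infty(\tau)v|^{-1/2}\,d\tau\ll|v|^{-1/2}.
\end{equation}
\end{enumerate}
\end{defn}

\begin{rmk}\label{trivial summand}
Admissibility does not depend on the norm on $V_0$. Moreover, \eqref{vector bound} extends to $v\in\wedge^k(V_0\oplus W)$ with the same constant. To see this, let $|v|=1$ and expand $v$ along the standard orthonormal basis of the exterior algebra of $W$. This gives unit vectors $v_i$ in exterior powers of $V_0$, and weights $p_i\geq0$ with sum $1$, such that $|gv|^2=\sum p_i|gv_i|^2$ for all $g\in\GL(V_0)$. By the convexity of $x^{-1/4}$, we get $|gv|^{-1/2}\leq\sum p_i|gv_i|^{-1/2}$.
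\end{rmk}

The proof of the next proposition follows \cite[\S5]{EMM}, with a weighted maximum in place of a weighted sum as in \cite{BQ}. We give the details because we need the dependence on the dimension.

\begin{prop}\label{average height}
Let $(V_0,b,u)$ be admissible and let $\varepsilon>0$. There is a constant $A$ such that, for every Euclidean space $V=V_0\oplus W$ of dimension $N$, every lattice $\Lambda\subset V$ and every $T\geq1$,
$$\int_{[-1,1]^r}\hgt(b(T)u(t)\Lambda)^{1/2}\,dt\leq\exp(AN^3)\,T^\varepsilon\,\hgt(\Lambda)^{1/2}.$$
\end{prop}

\begin{proof}
All constants in this proof depend only on $(V_0,b,u)$, unless indicated. Let $R\geq2$ be an integer, to be chosen at the end. For integers $s\geq0$ and $\tau\in[0,1]^r$, put
$$u_s(\tau)=b(R^s)u(\tau R^{-2s})b(R^s)^{-1},\qquad g_s(\tau)=b(R)u_s(\tau).$$
By Definition \ref{admissible}(1), the matrices $u_s(\tau)^{\pm1}$ are bounded, and
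$$g_s(\tau)=\big(1+O(R^{O(1)-s})\big)\,b(R)u_\infty(\tau).$$
By \eqref{distortion} and Remark \ref{trivial summand}, there is therefore an integer $K\geq1$, independent of $R$, with the following property. If $\rho=R^K$, $s\geq K$ and $0\neq v\in\wedge^kV$, then
\begin{equation}\label{one step}
\rho^{-1}|v|\leq|g_s(\tau)v|\leq\rho|v|,\qquad\int_{[0,1]^r}|g_s(\tau)v|^{-1/2}\,d\tau\ll|v|^{-1/2}.
\end{equation}

For a subgroup $\Delta$ of rank $k$, and for any lattice $\Lambda'\subset V$, define
$$\nu(\Delta)=\rho^{-3k(N-k)}|\Delta|^{-1},\qquad\mu(\Lambda')=\max_{\Delta\subset\Lambda'}\nu(\Delta).$$
The maximum is attained at a primitive subgroup, and $\mu\leq\hgt\leq\rho^{N^2}\mu$. We say that a primitive subgroup $\Delta\subset\Lambda'$ is large if $\nu(\Delta)\geq\rho^{-2}\mu(\Lambda')$.

We claim that there is at most one large subgroup of each rank. Suppose that $\Delta\neq\Delta'$ are large of rank $k$. Then $\Delta\cap\Delta'$ and $\Delta+\Delta'$ have ranks $k-j$ and $k+j$ for some $j\geq1$. Extend a basis of $\Delta\cap\Delta'$ to bases of $\Delta$ and $\Delta'$, and project orthogonally to $\Delta\cap\Delta'$. This gives the usual inequality $|\Delta\cap\Delta'|\,|\Delta+\Delta'|\leq|\Delta|\,|\Delta'|$. Hence
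$$\nu(\Delta\cap\Delta')\,\nu(\Delta+\Delta')\geq\rho^{6j^2}\nu(\Delta)\nu(\Delta')\geq\rho^2\mu(\Lambda')^2,$$
which is impossible. This proves the claim.

Let $s\geq K$. By the first part of \eqref{one step}, the maximum defining $\mu(g_s(\tau)\Lambda')$ is attained at the image of a large subgroup of $\Lambda'$. There are at most $N+1$ of these, so the second part of \eqref{one step} gives
\begin{equation}\label{margulis}
\int_{[0,1]^r}\mu(g_s(\tau)\Lambda')^{1/2}\,d\tau\ll N\mu(\Lambda')^{1/2}.
\end{equation}

Now put $I_s=\int_{[-1,1]^r}\mu(b(R^s)u(t)\Lambda)^{1/2}dt$. Divide $[-1,1]^r$ into cubes $t_0+R^{-2s}[0,1]^r$. On such a cube, write $t=t_0+R^{-2s}\tau$ and $\Lambda'=b(R^s)u(t_0)\Lambda$. Then
$$b(R^s)u(t)\Lambda=u_s(\tau)\Lambda',\qquad b(R^{s+1})u(t)\Lambda=g_s(\tau)\Lambda'.$$
We have $\mu(\Lambda')\ll\mu(u_s(\tau)\Lambda')$ by \eqref{distortion}. Thus \eqref{margulis} implies $I_{s+1}\leq CNI_s$ for $s\geq K$, with a constant $C\geq2$ independent of $R$. For $s\leq K$, \eqref{distortion} gives $I_s\leq R^{O(1)}\mu(\Lambda)^{1/2}$.

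Choose $R=\lceil(CN)^{1/\varepsilon}\rceil$. Then $I_s\leq R^{O(1)+\varepsilon s}\mu(\Lambda)^{1/2}$ for all $s$. Taking $s$ with $R^s\leq T<R^{s+1}$, we find that the integral in the proposition is at most $R^{O(N^2)}T^\varepsilon\hgt(\Lambda)^{1/2}$. Since $\log R\ll_\varepsilon N$, the proposition follows.
\end{proof}

\subsection{Three admissible triples}

\begin{lem}\label{sl2}
Let $U$ be a fixed finite-dimensional real representation of $\SL_2(\BR)$ with a norm. For $v\in U$ with $|v|\asymp1$ and $R\geq1$, put
$$\phi(\sigma)=\left|\begin{pmatrix}R&0\\0&R^{-1}\end{pmatrix}\begin{pmatrix}1&\sigma\\0&1\end{pmatrix}v\right|,\qquad\sigma\in[0,1].$$
\begin{enumerate}
\item If $U$ is a sum of representations $\Sym^n$ with $1\leq n\leq n_0$, then $\meas\{\phi<x\}\ll x^{1/n_0}/R$ for $0<x\leq1$.
\item If $U$ is a sum of representations $\Sym^n$ with $0\leq n\leq4$, then $\int_0^1\phi(\sigma)^{-1/2}d\sigma\ll1$.
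\end{enumerate}
\end{lem}

\begin{proof}
After projecting to an irreducible summand in which $v$ has a component of norm $\asymp1$, we may assume that $U=\Sym^n$. The case $n=0$ of (2) is clear, so let $n\geq1$. The highest weight coordinate shows that $\phi(\sigma)\gg R^n|p(\sigma)|$. Here $p$ is a polynomial of degree at most $n$ whose coefficients are the coordinates of $v$, up to non-zero constants. One of these coefficients has absolute value $\gg1$. Lagrange interpolation at $n+1$ well-spaced points of the set $\{\sigma\in[0,1]:|p(\sigma)|<\delta\}$ shows that this set has measure $O(\delta^{1/n})$. Hence $\meas\{\phi<x\}\ll x^{1/n}/R$, which proves (1).

If $n\leq4$, then also $\phi\gg R^{-4}$. Summing over the powers $x$ of $2$ with $R^{-4}\ll x\leq1$, we get $\int_0^1\phi^{-1/2}\ll1+\sum_xx^{-1/4}/R\ll1$.
\end{proof}

Let $\CP$ be the space of real polynomials of degree at most $3$, with orthonormal coordinates $(P(0),P'(0),P''(0),P'''(0))$. Define
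$$u(t)P=P(\cdot+t),\qquad b_1(T)=\diag(T^3,T,T^{-1},T^{-3}),\qquad b_2(T)=\diag(1,T,T^{-1},1).$$
On $\CP^2$, let $u(t_1,t_2)=u(t_1)\oplus u(t_2)$. We will use on $\CP^2$ the coordinates
\begin{equation}\label{coordinates}
(p,y_1,y_2,z_1,z_2,q,p^*,q^*)=(P_1-P_2,\,P_1',\,P_2',\,P_1'',\,P_2'',\,P_1''',\,P_2,\,P_2'''-P_1''')(0),
\end{equation}
and in these coordinates we set $b_3(T)=\diag(T^3,T,T,T^{-1},T^{-1},T^{-3},1,1)$.

\begin{prop}\label{three triples}
The triples $(\CP,b_1,u)$, $(\CP,b_2,u)$ and $(\CP^2,b_3,u)$ are admissible.
\end{prop}

\begin{proof}
The generator of $u$ on $\CP$ has entries $1,1,1$ just above the diagonal and zeros elsewhere. Hence
\begin{equation}\label{scaling}
b_1(T)u(\tau/T^2)=u(\tau)b_1(T),
\end{equation}
and for the first triple we take $u_\infty=u$. Then $b_1$ and $u$ come from the representation $\Sym^3$ of $\SL_2$. Its exterior powers are $\Sym^0$, $\Sym^3$ and $\Sym^4\oplus\Sym^0$, so Lemma \ref{sl2}(2) applies.

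For the second triple, the generator of $\tau\mapsto b_2(T)u(\tau/T^2)b_2(T)^{-1}$ has entries $T^{-3},1,T^{-3}$. We let $u_\infty$ have the generator with entries $0,1,0$. Then $b_2$ and $u_\infty$ come from $\Sym^1\oplus\Sym^0\oplus\Sym^0$, and Lemma \ref{sl2}(2) applies again.

We turn to the third triple. In the coordinates \eqref{coordinates}, the two generators of $u$ are the vector fields
$$(\dot p,\dot y_1,\dot z_1)=(y_1,z_1,q)\qquad\text{and}\qquad(\dot p,\dot y_2,\dot z_2,\dot p^*)=(-y_2,z_2,q+q^*,y_2),$$
the other components being zero. Conjugate by $b_3(T)$ and divide by $T^2$. The two matrix entries involving $p^*$ or $q^*$ are multiplied by $T^{-3}$, and the others are unchanged. We may therefore take $u_\infty(\tau)=\exp(\tau_1E_1+\tau_2E_2)$, where
$$E_i:\ e_q\mapsto e_{z_i}\mapsto e_{y_i}\mapsto(-1)^{i-1}e_p$$
and $E_i$ kills the other basis vectors. Note that $E_1E_2=E_2E_1=0$. By Remark \ref{trivial summand}, it is enough to prove \eqref{vector bound} for unit vectors $v\in\wedge^kU$, where $U$ is the span of the first six basis vectors.

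The operator $E=E_1-E_2$ acts on $U$ by
$$e_q\mapsto e_{z_1}-e_{z_2}\mapsto e_{y_1}+e_{y_2}\mapsto2e_p\mapsto0,\qquad e_{z_1}+e_{z_2}\mapsto e_{y_1}-e_{y_2}\mapsto0.$$
Thus $b_3$ and $\exp(\sigma E)$ come from an action of $\SL_2$ for which $U=\Sym^3\oplus\Sym^1$. Since
$$u_\infty(\tau)=\exp(\tau_1E)\exp((\tau_1+\tau_2)E_2),$$
we can apply Lemma \ref{sl2} on each line $\tau_1+\tau_2=\text{constant}$. If $k\neq3$, the weights of $\wedge^kU$ are at most $4$, and part (2) of the lemma gives \eqref{vector bound}.

It remains to treat $k=3$, where the weights are $\pm1,\pm3,\pm5$. For $0<x\leq1$, put
$$\Omega_x=\{\tau\in[0,1]^2:\ |b_3(R)u_\infty(\tau)v|<x\}.$$
By Lemma \ref{sl2}(1), each of the above lines meets $\Omega_x$ in a set of measure $O(x^{1/5}/R)$.

We next show that $\Omega_x$ has diameter $O(R^3x)$. We may assume that $R^3x$ is small. The weight $-5$ occurs only on the line spanned by $v_0=e_q\wedge e_{z_1}\wedge e_{z_2}$. So for $\tau\in\Omega_x$ we have $u_\infty(\tau)v=\lambda v_0+O(R^3x)$ with $|\lambda|\asymp1$. If $\tau+\delta$ also lies in $\Omega_x$, it follows that $u_\infty(\delta)v_0$ is within $O(R^3x)$ of the line $\BR v_0$. The component of weight $-3$ of $u_\infty(\delta)v_0$ is
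$$\delta_1\,e_q\wedge e_{y_1}\wedge e_{z_2}+\delta_2\,e_q\wedge e_{z_1}\wedge e_{y_2}.$$
Hence $|\delta|\ll R^3x$, as asserted.

The two bounds together give $\meas(\Omega_x)\ll\min(1,R^3x)\,x^{1/5}/R$. Summing over the powers $x\leq1$ of $2$, we conclude that the integral in \eqref{vector bound} is
$$\ll1+R^{-1}\sum_x\min(1,R^3x)\,x^{-3/10}\ll1+R^{-1/10}.$$
This completes the proof.
\end{proof}

\begin{cor}\label{two stages}
Let $\varepsilon>0$. There is a constant $A=A(\varepsilon)$ such that the following holds for all $S,T\geq1$.
\begin{enumerate}
\item If $\Lambda$ is a lattice in a space $\CP\oplus W$ of dimension $N$, then
$$\int_0^1\hgt\big(b_2(T)b_1(S)u(t)\Lambda\big)^{1/2}dt\leq\exp(AN^3)(ST)^\varepsilon\hgt(\Lambda)^{1/2}.$$
\item If $\Lambda$ is a lattice in $\CP^2$, then
$$\int_{[0,1]^2}\hgt\big(b_3(T)(b_1(S)\oplus b_1(S))u(t)\Lambda\big)^{1/2}dt\leq A(ST)^\varepsilon\hgt(\Lambda)^{1/2}.$$
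\end{enumerate}
\end{cor}

\begin{proof}
For any non-negative measurable function $\Phi$ on $\BR^r$, we have
$$\int_{[0,1]^r}\Phi(t)\,dt\leq\int_{[-1,1]^r}\int_{[0,1]^r}\Phi(t+\tau/S^2)\,d\tau\,dt.$$
In case (1), the lattice at $t+\tau/S^2$ is $b_2(T)u(\tau)\cdot b_1(S)u(t)\Lambda$ by \eqref{scaling}. We apply Proposition \ref{average height} to the integral over $\tau$ with the second triple, and then to the integral over $t$ with the first triple. In case (2) we argue in the same way, using the third triple for $\tau$ and then the first triple for $t_1$ and for $t_2$ in turn.
\end{proof}

\section{Theta series}\label{sec theta}

\subsection{The bound by the height}
Let $L\in\GL_n(\BR)$ and let $Q$ be a real quadratic form on $\BR^n$. We attach to them the lattice
$$\Lambda(L,Q)=\big\{\big(Lh,\ {}^tL^{-1}(\nabla Q(h)+j)\big):\ h,j\in\BZ^n\big\}\subset\BR^{2n}.$$
Estimates of the following kind are well known; see for example \cite{BGHM}.

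\begin{lem}\label{theta bound}
For every $v\in\BR^n$ and every real affine function $\ell$, the series
$$\Theta=\sum_{k\in\BZ^n}\exp(-\pi|Lk-v|^2)\,e(Q(k)+\ell(k))$$
satisfies $|\Theta|\leq\exp(O(n^2))\,|\det L|^{-1/2}\,\hgt(\Lambda(L,Q))^{1/2}$, with an absolute implied constant.
\end{lem}

\begin{proof}
Write $\Lambda=\Lambda(L,Q)$. Expand $|\Theta|^2$ as a sum over pairs $(k+h,k)$. The parallelogram law gives
$$|\Theta|^2\leq\sum_h\exp\big(-\tfrac\pi2|Lh|^2\big)\Big|\sum_k\exp\big(-2\pi|L(k+\tfrac h2)-v|^2\big)\,e(\nabla Q(h)\cdot k)\Big|.$$
Applying Poisson summation in $k$ and taking absolute values, we obtain
$$|\Theta|^2\leq|\det L|^{-1}\sum_{\lambda\in\Lambda}\exp\big(-\tfrac\pi2|\lambda|^2\big).$$

Consider the points of $\Lambda$ of norm at most $\rho$, where $\rho\geq1$. Let $\Delta$ be the group they generate and let $m\leq2n$ be its rank. The parallelepiped spanned by $m$ independent points among them contains a fundamental domain for $\Delta$ in its real span. The translates of this domain by our points are disjoint, and they lie in an $m$-dimensional ball of radius $(m+1)\rho$. So the number of points is at most
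$$(2(m+1)\rho)^m/|\Delta|\leq((4n+2)\rho)^{2n}\hgt(\Lambda).$$
The lemma follows on summing over the shells $\rho-1\leq|\lambda|<\rho$ for $\rho=1,2,\dots$.
\end{proof}

\subsection{The integral representation of $B(c)$}
From now on we write
$$Z=X^{1/3},\qquad q_t(c,x)=a(3tx^2-3t^2cx+t^3c^2).$$

\begin{prop}\label{unfolding}
For each $X$, there are a function $\psi$ on $\BR^2$ with $\|\psi\|_1\ll1$ and real affine functions $\ell_{t,\xi}(c,x)$, depending continuously on $(t,\xi)$, such that for all integers $X\leq c\leq2X$,
$$B(c)=X^{1/6}\int_0^1\int_{\BR^2}\psi(\xi)\sum_{x\in\BZ}\exp\Big(-\pi\frac{(x-ct)^2}{Z^2}\Big)e\big(q_t(c,x)+\ell_{t,\xi}(c,x)\big)\,d\xi\,dt.$$
\end{prop}

\begin{proof}
Fix $\phi_1\in C_c^\infty(\BR)$ with integral $1$. For each residue class $x_0$ modulo $c$, we have
$$\int_0^1\sum_{x\equiv x_0\ (c)}\phi_1\Big(\frac{x-ct}Z\Big)dt=\int_\BR\phi_1\Big(\frac{x_0-ct}Z\Big)dt=\frac Zc.$$
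Therefore
$$B(c)=\frac{\sqrt c}Z\int_0^1\sum_{x\in\BZ}\phi_1\Big(\frac{x-ct}Z\Big)e\Big(\frac{f(x)}c\Big)dt.$$
A direct expansion gives
$$\frac{f(x)}c=q_t(c,x)+\ell_t(c,x)+\frac{f(x-ct)}c,\qquad\ell_t(c,x)=a_2(2tx-t^2c)+a_1t.$$
Fix $\phi_2\in C_c^\infty((0,\infty))$ equal to $1$ on $[1,2]$, and put
$$\Psi(s,y)=\sqrt s\,\phi_2(s)\,\phi_1(y)\,\exp(\pi y^2)\,e\Big(\frac{f(Zy)}{Xs}\Big).$$
Since $\sqrt X/Z=X^{1/6}$, for $X\leq c\leq 2X$ we obtain
$$B(c)=X^{1/6}\int_0^1\sum_{x\in\BZ}\Psi\Big(\frac cX,\frac{x-ct}Z\Big)\exp\Big(-\pi\frac{(x-ct)^2}{Z^2}\Big)e\big(q_t(c,x)+\ell_t(c,x)\big)\,dt.$$
The polynomial $f(Zy)/X$ has bounded coefficients because $Z^3=X$. So $\Psi$ is supported in a fixed compact set, and each of its derivatives is bounded independently of $X$. Its Fourier transform $\psi$ thus satisfies $\|\psi\|_1\ll1$, and the proposition follows by Fourier inversion.
\end{proof}

\subsection{Sharp cutoffs}
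Put $\eta=1/(12X)$. Choose a smooth function $\chi$ which vanishes outside $(0,1)$, equals $1$ on $[\eta,1-\eta]$, and satisfies $\chi^{(j)}\ll\eta^{-j}$ for $j\leq2$. By partial integration, the Fourier transform $\varphi(\xi)$ of $\chi(s)\exp(\pi s^2)$ is $\ll\min(1,|\xi|^{-1},\eta^{-1}\xi^{-2})$, and the same bound holds for $\hat\chi$. Hence
\begin{equation}\label{cutoff}
\chi(s)=\exp(-\pi s^2)\int_\BR\varphi(\xi)e(\xi s)\,d\xi=\int_\BR\hat\chi(\xi)e(\xi s)\,d\xi,\qquad\|\varphi\|_1+\|\hat\chi\|_1\ll\log2X.
\end{equation}
For $Y\leq X$ and $c\in\BZ$, the value $\chi((c-X-\frac12)/Y)$ is $1$ if $X<c\leq X+Y$ and $0$ otherwise. The next lemma allows us to detect integer parts with $\chi$ as well.

\begin{lem}\label{gap}
Given $\gamma,\theta\in\BR$, there are $\gamma',\theta'\in\BR$ such that
$$\eta\leq\gamma'c+\theta'-\lfloor\gamma c+\theta\rfloor\leq1-\eta\qquad\text{for all integers }1\leq c\leq2X.$$
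\end{lem}

\begin{proof}
Consider the triples $(\gamma',\theta',\eta')$ with $\eta'\geq0$ that satisfy these inequalities with $\eta'$ in place of $\eta$. They form a compact polytope. It contains a point with $\eta'>0$: take $\gamma'=\gamma$ and $\theta'$ slightly larger than $\theta$. Hence it has a vertex with $\eta'>0$. This vertex solves three independent linear equations with integral right hand sides and with coefficient rows of the form $(c,1,\pm1)$. Their determinant has absolute value at most $12X$, so $\eta'\geq1/(12X)$ by Cramer's rule.
\end{proof}

\section{The estimate for quadratic phases}\label{sec phases}
This section is devoted to the proof of Theorem \ref{main 1}. Denote the sum in the theorem by $\Sigma$. We will bound $\Sigma$ by an average of heights, and then identify the lattices that occur.

\subsection{The reduction to heights}
Write $\gamma=(\gamma_1,\dots,\gamma_d)$. By Lemma \ref{gap}, we may change $\gamma_i$ and $\theta_i$, without changing $\Sigma$, so that the fractional part of $\gamma_ic+\theta_i$ lies in $[\eta,1-\eta]$ for $1\leq c\leq2X$. Then
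$$\Sigma=\sum_{c\in\BZ}\sum_{m\in\BZ^d}\chi\Big(\frac{c-X-\frac12}Y\Big)\prod_{i=1}^d\chi(\gamma_ic+\theta_i-m_i)\cdot e(Q(c,m))\,B(c),$$
where only $X<c\leq 2X$ contribute. We first replace $B(c)$ by the right hand side of Proposition \ref{unfolding}, which is a bounded function of $c\in\BZ$. We then expand the $d+1$ factors $\chi$ by the first formula in \eqref{cutoff}. All sums and integrals converge absolutely.

The resulting sum over $(c,x,m)\in\BZ^{d+2}$ is a theta series as in Lemma \ref{theta bound}, with
$$L_t(c,x,m)=\Big(\frac cY,\ \frac{x-ct}Z,\ m-c\gamma\Big),\qquad Q_t(c,x,m)=q_t(c,x)+Q^{(2)}(c,m).$$
Here $Q^{(2)}$ is the homogeneous quadratic part of $Q$. The integration variables other than $t$ affect only the affine function $\ell$. Since $|\det L_t|^{-1}=YZ$, we obtain
\begin{equation}\label{reduction}
|\Sigma|\leq\exp\big(O((d+1)^2)\big)(\log2X)^{d+1}\,Y^{1/2}X^{1/3}\int_0^1\hgt(\Lambda(L_t,Q_t))^{1/2}\,dt.
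\end{equation}

\subsection{The lattice}
Let $h=(c,x,m)$ and $j=(j_0,j_1,j')$ run over $\BZ\times\BZ\times\BZ^d$. Put
$$\zeta_0=j_0+\partial_cQ^{(2)}(c,m),\qquad\zeta=j'+\nabla_mQ^{(2)}(c,m).$$
Then $\nabla Q_t(h)+j=(\xi_0,\xi_1,\zeta)$, where
$$\xi_0=\zeta_0+a(2t^3c-3t^2x),\qquad\xi_1=j_1+a(6tx-3t^2c).$$
From the definition of $L_t$, we have
$${}^tL_t^{-1}(\xi_0,\xi_1,\zeta)=\big(Y(\xi_0+t\xi_1+\gamma\cdot\zeta),\ Z\xi_1,\ \zeta\big).$$
We attach to $(h,j)$ the polynomial
$$P(s)=-acs^3+3axs^2+j_1s+\zeta_0+\gamma\cdot\zeta,$$
which does not depend on $t$. It satisfies
\begin{equation}\label{jet}
P(t)=\xi_0+t\xi_1+\gamma\cdot\zeta,\quad P'(t)=\xi_1,\quad P''(t)=6a(x-ct),\quad P'''(t)=-6ac.
\end{equation}
So, up to the order of the coordinates, the vector of $\Lambda(L_t,Q_t)$ indexed by $(h,j)$ is
$$\Big(YP(t),\ ZP'(t),\ \frac{P''(t)}{6aZ},\ -\frac{P'''(t)}{6aY},\ m-c\gamma,\ \zeta\Big).$$

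Let $\Lambda_0\subset\CP\oplus\BR^{2d}$ be the set of all the triples $(P,m-c\gamma,\zeta)$. Put $S=Y^{1/3}$ and $T=(X/Y)^{1/3}$, so that $b_2(T)b_1(S)=\diag(Y,Z,Z^{-1},Y^{-1})$. By \eqref{distortion}, we have
\begin{equation}\label{orbit}
\hgt(\Lambda(L_t,Q_t))\ll\hgt\big(b_2(T)b_1(S)u(t)\Lambda_0\big).
\end{equation}
On the right, the phase $w$ enters only through $\Lambda_0$. The uniformity in Theorem \ref{main 1} comes from the following observation.

\begin{lem}
The set $\Lambda_0$ is a lattice, and $\hgt(\Lambda_0)=1$.
\end{lem}

\begin{proof}
The linear map
$$(c,x,m,j',j_1,j_0)\mapsto\big(P'''(0),P''(0),m-c\gamma,\zeta,P'(0),P(0)\big)$$
is lower triangular, with diagonal entries $-6a,6a,1,\dots,1$. Its exterior powers are lower triangular for the lexicographic order, with diagonal entries of absolute value at least $1$. Hence the image of a non-zero vector of $\wedge^k\BZ^{2d+4}$ has a first non-zero coordinate of absolute value at least $1$. Thus $|\Delta|\geq1$ for every subgroup $\Delta\subset\Lambda_0$.
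\end{proof}

By \eqref{orbit} and Corollary \ref{two stages}(1) with $N=2d+4$, the integral in \eqref{reduction} is at most $\exp(O((d+1)^3))X^{\varepsilon/2}$. Moreover
$$(\log2X)^{d+1}\leq(d+1)!\,(2/\varepsilon)^{d+1}(2X)^{\varepsilon/2}.$$
Inserting these two bounds into \eqref{reduction} proves Theorem \ref{main 1}.

\section{The estimate for shifted correlations}\label{sec shifts}
We will now apply the same argument to a product of two cubic sums with nearby moduli, and deduce Theorem \ref{main 2}.

\subsection{A sum over pairs of moduli}

\begin{prop}\label{pairs}
Uniformly for $H\leq X$ and $\beta\in\BR$, we have
$$\sum_{X<c_1,c_2\leq2X}B(c_1)\overline{B(c_2)}\exp\Big(-\pi\frac{(c_1-c_2)^2}{H^2}\Big)e(\beta(c_1-c_2))\ll X^{7/6+\varepsilon}H^{1/2}.$$
\end{prop}

\begin{proof}
We detect the range of $c_i$ by $\chi((c_i-X-\frac12)/X)$ and insert Proposition \ref{unfolding} for both cubic sums. We then expand the cutoff in $c_1$ by the first formula in \eqref{cutoff}, and the cutoff in $c_2$ by the second. For $t=(t_1,t_2)\in[0,1]^2$, the sum over $(c_1,c_2,x_1,x_2)\in\BZ^4$ is a theta series with
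$$L_t(c_1,c_2,x_1,x_2)=\Big(\frac{c_1}X,\ \frac{c_2-c_1}H,\ \frac{x_1-c_1t_1}Z,\ \frac{x_2-c_2t_2}Z\Big)$$
and $Q_t=q_{t_1}(c_1,x_1)-q_{t_2}(c_2,x_2)$. By Lemma \ref{theta bound}, the sum in the proposition is
\begin{equation}\label{reduction 2}
\ll(\log2X)^2X^{1/3}(XHZ^2)^{1/2}\int_{[0,1]^2}\hgt(\Lambda(L_t,Q_t))^{1/2}\,dt.
\end{equation}

Let $\Lambda_0\subset\CP^2$ be the lattice of all pairs of polynomials
$$P_i(s)=-ac_is^3+3ax_is^2+j_is+k_i,\qquad c_i,x_i,j_i,k_i\in\BZ,\quad i=1,2.$$
It is contained in $\BZ^8$, so its height is $1$. The computation \eqref{jet} shows that $\Lambda(L_t,Q_t)$ consists of the vectors
$$\Big(-\frac{P_1'''}{6aX},\ -\frac{P_2'''-P_1'''}{6aH},\ \frac{P_1''}{6aZ},\ \frac{P_2''}{6aZ},\ X(P_1-P_2),\ -HP_2,\ ZP_1',\ -ZP_2'\Big),$$
where $(P_1,P_2)\in\Lambda_0$, and $P_i$ and its derivatives are evaluated at $t_i$. Put $S=H^{1/3}$ and $T=(X/H)^{1/3}$. Comparing with \eqref{coordinates}, we see that $\Lambda(L_t,Q_t)$ is the image of
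$$b_3(T)(b_1(S)\oplus b_1(S))u(t)\Lambda_0$$
under a linear isomorphism depending only on $a$. By Corollary \ref{two stages}(2), the integral in \eqref{reduction 2} is $O(X^{\varepsilon/2})$. Since $X^{1/3}(XHZ^2)^{1/2}=X^{7/6}H^{1/2}$, the proposition follows.
\end{proof}

\subsection{The proof of Theorem \ref{main 2}}
The deduction is a Fourier argument of the kind used in \cite{MRT}. For a power $M$ of $2$, let $B_M$ be the restriction of $B$ to $(M,2M]$, extended by zero to $\BZ$. Put
$$C(h)=\sum_{c\leq X}B_M(c+h)w(c),\qquad\|w\|^2=\sum_{c\leq X}|w(c)|^2.$$
In the theorem we have $2\leq c+h\leq2X$. It is therefore enough to prove, for each such $M$ with $1\leq M<2X$, that
\begin{equation}\label{dyadic}
\sum_{h=1}^H|C(h)|^2\ll M^{7/6+\varepsilon}H^{1/2}\|w\|^2.
\end{equation}
Let $F(\alpha)=\sum_cB_M(c)e(\alpha c)$ and $G(\alpha)=\sum_{c\leq X}w(c)e(-\alpha c)$. Then $C(h)$ is the $h$-th Fourier coefficient of $FG$.

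If $M\leq H$, then Parseval's identity and Theorem \ref{main 1} give
$$\sum_h|C(h)|^2\leq\|F\|_\infty^2\|w\|^2\ll M^{5/3+\varepsilon}\|w\|^2,$$
which implies \eqref{dyadic}.

Suppose that $M>H$. The kernel $K(\alpha)=\sum_{h\in\BZ}\exp(-\pi h^2/H^2)e(h\alpha)$ is even, and it is positive by Poisson summation. Using
$$2|F(\alpha)G(\alpha)F(\beta)G(\beta)|\leq|F(\alpha)G(\beta)|^2+|F(\beta)G(\alpha)|^2,$$
we get
\begin{align*}
\sum_{h\in\BZ}\exp(-\pi h^2/H^2)|C(h)|^2&=\int_0^1\!\!\int_0^1F(\alpha)G(\alpha)\overline{F(\beta)G(\beta)}K(\alpha-\beta)\,d\alpha\,d\beta\\
&\leq\|w\|^2\sup_\beta\int_0^1|F(\alpha)|^2K(\alpha-\beta)\,d\alpha.
\end{align*}
The last integral is the sum in Proposition \ref{pairs}, with $M$ in place of $X$. This gives \eqref{dyadic} and completes the proof of Theorem \ref{main 2}.

\section{Nilsequences and the Gowers norm}\label{sec nil}

\subsection{Nilsequences of degree two}
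We use the conventions of \cite{GT2,LSS}, and recall what they amount to in degree two. A nilmanifold of degree two is a quotient $G/\Gamma$ of a connected, simply connected nilpotent Lie group by a lattice, together with a closed connected rational central subgroup $G_2\supset[G,G]$. A polynomial sequence is a map $g(c)=g_0g_1^cg_2^{c(c-1)/2}$ with $g_0,g_1\in G$ and $g_2\in G_2$.

Let $n=\dim G$ and $d=\dim G/G_2$. An adapted Mal'cev basis identifies $G$ with $\BR^d\times\BR^{n-d}$, $G_2$ with the second factor, and $\Gamma$ with $\BZ^n$. The group law becomes
$$(x,z)(x',z')=(x+x',\,z+z'+\Pi(x,x')),$$
where $\Pi$ is a bilinear map whose non-zero coefficients are structure constants of the basis. If the complexity is at most $M$, these coefficients are at most $M$ in absolute value. The distance between $y\Gamma$ and $y'\Gamma$ is at most the sup-norm of the coordinates of $yy'^{-1}$. The Lipschitz norm of a function includes its sup-norm.

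The relation between such nilsequences and bracket polynomials is standard (compare \cite{GT1}). We need it in the following form.

\begin{lem}\label{expansion}
Let $g$ be a polynomial sequence on a nilmanifold $G/\Gamma$ of degree two and dimension $n\geq1$.
\begin{enumerate}
\item If $F$ is smooth, then $F(g(c)\Gamma)=\sum_i\lambda_iw_i(c)$, where the $w_i$ are quadratic phases with at most $n$ brackets and $\sum|\lambda_i|\ll_{G/\Gamma,F}1$.
\item Suppose that the complexity of $G/\Gamma$ and the Lipschitz norm of $F$ are at most $M$, where $M\geq2$. Let $0<\epsilon<1$. Then $F(g(c)\Gamma)$ is uniformly within $\epsilon$ of such a sum with $\sum|\lambda_i|\leq(nM/\epsilon)^{O(n)}$. The implied constant is absolute.
\end{enumerate}
\end{lem}

\begin{proof}
In coordinates, $g(c)=(x(c),z(c))$ with $x$ affine and $z$ of degree at most two. Multiplying on the right by $(-\lfloor x\rfloor,0)\in\Gamma$, we see that $g(c)\Gamma$ is represented by
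\begin{equation}\label{representative}
\big(x(c)-\lfloor x(c)\rfloor,\ z(c)-\Pi(x(c),\lfloor x(c)\rfloor)\big).
\end{equation}
Fix $\phi\in C_c^\infty((-\frac12,\frac32))$ with values in $[0,1]$ and equal to $1$ on $[0,1]$. The function $\phi(x_1)\cdots\phi(x_d)F((x,z)\Gamma)$ defines a function $\tilde F$ on the torus $(\BR/2\BZ)^d\times(\BR/\BZ)^{n-d}$, and $F(g(c)\Gamma)$ is the value of $\tilde F$ at \eqref{representative}. Every character of this torus, evaluated at \eqref{representative}, is a quadratic phase with $d$ brackets. So (1) follows from the Fourier expansion of $\tilde F$.

For (2), note that
$$(x,z)(x',z')^{-1}=(x-x',\,z-z'-\Pi(x-x',x')).$$
Hence $\tilde F$ is bounded by $M$ and has Lipschitz constant $(nM)^{O(1)}$. Its convolution with a product of Fej\'er kernels of a suitable degree $D=(nM/\epsilon)^{O(1)}$ is uniformly within $\epsilon$ of $\tilde F$. This convolution has at most $(2D+1)^n$ non-zero Fourier coefficients, each of absolute value at most $M$.
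\end{proof}

\begin{proof}[Proof of Corollary \ref{cor nil}]
By Theorem \ref{main 1} and a dyadic subdivision, we have $\sum_{c\leq X}B(c)w(c)\ll_dX^{5/6+\varepsilon}$ for every quadratic phase $w$ with $d$ brackets. Part (1) is the case $d=0$, and Part (2) follows from Lemma \ref{expansion}(1).
\end{proof}

\subsection{The proof of Theorem \ref{main 3}}
Write $[Y]=\{1,\dots,Y\}$. For functions $\phi_\omega$ on $\BZ$ supported in $[Y]$ and indexed by $\omega\in\{0,1\}^3$, put
$$\langle(\phi_\omega)\rangle=Y^{-4}\sum_{n\in\BZ}\sum_{h\in\BZ^3}\prod_\omega\phi_\omega(n+\omega\cdot h).$$
Up to a normalizing factor $\asymp1$, the eighth power of $\|\phi\|_{U^3[Y]}$ is this expression with $\phi_\omega=\phi$ or $\bar\phi$ according as $\omega_1+\omega_2+\omega_3$ is even or odd. The Gowers--Cauchy--Schwarz inequality and H\"older's inequality give
\begin{equation}\label{gcs}
\langle(\phi_\omega)\rangle\ll\prod_\omega\|\phi_\omega\|_{U^3[Y]},\qquad\|\phi\|_{U^3[Y]}\ll\|\phi\|_8:=\Big(\frac1Y\sum_{n\in[Y]}|\phi(n)|^8\Big)^{1/8}.
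\end{equation}
We will use the degree two case of the inverse theorem of Leng, Sah and Sawhney.

\begin{thm}[{\cite[Theorem 1.2]{LSS}}]\label{inverse}
Let $0<\delta<1/2$, and suppose that $|\phi|\leq1$ and $\|\phi\|_{U^3[Y]}\geq\delta$. Then there is $M\leq\exp((\log1/\delta)^{O(1)})$ such that
$$\Big|\frac1Y\sum_{n\in[Y]}\phi(n)\overline{F(g(n)\Gamma)}\Big|\geq\frac1M$$
for some nilmanifold $G/\Gamma$ of degree two, of dimension at most $(\log1/\delta)^{O(1)}$ and complexity at most $M$, some polynomial sequence $g$, and some function $F$ of Lipschitz norm at most $M$.
\end{thm}

Since $B$ is unbounded, we will apply this theorem to dual functions. This device is called stashing by Manners \cite{Ma}; it is combined with the inverse theorem in a similar way in \cite{AS}.

Let $\delta=\exp(-(\log X)^\kappa)$, with $\kappa>0$ to be chosen below, and let $X$ be large in terms of $f$, $\varepsilon$ and $\kappa$. Put $\phi(n)=B(X+n)$ for $n\in[Y]$, and $\phi(n)=0$ otherwise. Shiu's theorem \cite{Sh} gives $\sum_{X<c\leq X+Y}\sigma_0(c)^8\ll Y(\log X)^{255}$ for $X^{1/2}\leq Y\leq X$. Hence $\|\phi\|_8\leq1/\delta$ by \eqref{weil}. We assume that $\|\phi\|_{U^3[Y]}\geq\delta$ and derive a contradiction.

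We write $\CM$ for a positive quantity bounded by $\exp((\log1/\delta)^{O(1)})$ with an absolute implied constant; it may change from line to line. We call a tuple $(\phi_\omega)$ good if
$$\|\phi_\omega\|_8\leq1/\delta\ \text{ for all }\omega,\qquad|\langle(\phi_\omega)\rangle|\geq1/\CM.$$
By our assumption, the tuple formed from $\phi$ and $\bar\phi$ is good.

\begin{lem}\label{stashing}
Any given entry $\phi_{\omega_0}$ of a good tuple can be replaced by the restriction to $[Y]$ of a nilsequence of degree two, so that the tuple remains good. The nilsequence may be taken bounded by $1$, with dimension at most $(\log1/\delta)^{O(1)}$, and with complexity and Lipschitz norm at most $\CM$.
\end{lem}

\begin{proof}
We have $\langle(\phi_\omega)\rangle=Y^{-1}\sum_n\phi_{\omega_0}(n)D(n)$, where
$$D(n)=Y^{-3}\sum_{h\in\BZ^3}\prod_{\omega\neq\omega_0}\phi_\omega(n+(\omega-\omega_0)\cdot h)\quad\text{for }n\in[Y],$$
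and $D(n)=0$ otherwise. Only $h$ with all $|h_i|<Y$ contribute. On this range, each of the seven linear forms $(\omega-\omega_0)\cdot h$ takes any given value $O(Y^2)$ times. So $D(n)\ll\delta^{-7}$ by H\"older's inequality.

Cauchy's inequality gives $Y^{-1}\sum_n|D(n)|^2\geq1/\CM$. The left hand side is the value of $\langle\cdot\rangle$ when $\phi_{\omega_0}$ is replaced by $\bar D$. Hence $\|D\|_{U^3[Y]}\geq1/\CM$ by \eqref{gcs}. Applying Theorem \ref{inverse} to $D/\|D\|_\infty$, we find a nilsequence with the stated bounds on dimension, complexity and Lipschitz norm, such that
$$\Big|\frac1Y\sum_{n\in[Y]}D(n)\overline{F(g(n)\Gamma)}\Big|\geq\frac1\CM.$$
We replace $\phi_{\omega_0}$ by the restriction to $[Y]$ of $\overline{F(g(n)\Gamma)}/\max(1,\|F\|_\infty)$.
\end{proof}

We apply Lemma \ref{stashing} to the seven entries with $\omega\neq0$ in turn. At most $8Y^3$ vectors $h$ contribute to $\langle\cdot\rangle$. So there are a vector $h$, an interval $J\subset[Y]$, and nilsequences as in the lemma, such that
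$$\Big|\sum_{n\in J}B(X+n)\prod_{\omega\neq0}F_\omega\big(g_\omega(n+\omega\cdot h)\Gamma_\omega\big)\Big|\geq\frac Y\CM.$$
Now replace each nilsequence by its approximation from Lemma \ref{expansion}(2). The error is $O(\epsilon Y/\delta)$, which is less than half of the right hand side for a suitable $\epsilon$ with $1/\epsilon\leq\CM$.

A translate of a quadratic phase with brackets is again such a phase. The same is true of a product, and the numbers of brackets add. We therefore obtain a quadratic phase $w$ with $d\leq(\log1/\delta)^{O(1)}$ brackets for which
$$\Big|\sum_{c\in X+J}B(c)w(c)\Big|\geq\frac Y\CM.$$
By Theorem \ref{main 1}, the left hand side is at most $\exp(A(d+1)^3)Y^{1/2}(2X)^{1/3+\varepsilon/4}$, with $A=A(f,\varepsilon/4)$. Since $Y^{1/2}\geq X^{1/3+\varepsilon/2}$, taking logarithms gives
$$\log X\ll_{f,\varepsilon}(\log1/\delta)^C=(\log X)^{C\kappa},$$
where $C\geq1$ is an absolute constant. For $\kappa=1/(2C)$ this is false when $X$ is large. Hence $\|\phi\|_{U^3[Y]}<\delta$, and Theorem \ref{main 3} is proved.

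\begin{thebibliography}{BGHM}

\bibitem[AS]{AS} D. Altman and M. Sawhney, \emph{On polynomial progressions via transference}, arXiv:2506.13010.

\bibitem[BQ]{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on finite volume homogeneous spaces}, Invent. Math. \textbf{187} (2012).

\bibitem[BGHM]{BGHM} P. Buterus, F. G\"otze, T. Hille and G. Margulis, \emph{Distribution of values of quadratic forms at integral points}, Invent. Math. \textbf{227} (2022).

\bibitem[Cub]{Cub} \emph{Cubic exponential sums over number fields: first moment and sign changes}, preprint, arXiv:2612.29720.

\bibitem[DI]{DI} W. Duke and H. Iwaniec, \emph{A relation between cubic exponential and Kloosterman sums}, Contemp. Math. \textbf{143} (1993).

\bibitem[ESS]{ESS} E. H. El Abdalaoui, I. E. Shparlinski and R. S. Steiner, \emph{Chowla and Sarnak conjectures for Kloosterman sums}, arXiv:2211.00379.

\bibitem[EMM]{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998).

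\bibitem[FM]{FM} \'E. Fouvry and P. Michel, \emph{Sommes de modules de sommes d'exponentielles}, Pacific J. Math. \textbf{209} (2003).

\bibitem[GT1]{GT1} B. Green and T. Tao, \emph{Quadratic uniformity of the M\"obius function}, Ann. Inst. Fourier \textbf{58} (2008).

\bibitem[GT2]{GT2} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012).

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem[KS]{KS} E. Kowalski and K. Soundararajan, \emph{Exponential sums, twisted multiplicativity and moments}, arXiv:2107.06527.

\bibitem[LSS]{LSS} J. Leng, A. Sah and M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17994.

\bibitem[LP]{LP} R. Livn\'e and S. J. Patterson, \emph{The first moment of cubic exponential sums}, Invent. Math. \textbf{148} (2002), 79--116.

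\bibitem[Lo]{Lo} B. Louvel, \emph{On the distribution of cubic exponential sums}, Forum Math. \textbf{26} (2014).

\bibitem[Ma]{Ma} F. Manners, \emph{True complexity and iterated Cauchy--Schwarz}, preprint, 2021.

\bibitem[MR]{MR} Z. Mao and S. Rallis, \emph{A trace formula for dual pairs}, Duke Math. J. \textbf{87} (1997).

\bibitem[MWZ]{MWZ} Z. Mao, C. Wan and L. Zhang, \emph{BZSV duality for some strongly tempered spherical varieties}, preprint, 2023.

\bibitem[MRT]{MRT} K. Matom\"aki, M. Radziwi{\l}{\l} and T. Tao, \emph{An averaged form of Chowla's conjecture}, Algebra Number Theory \textbf{9} (2015).

\bibitem[P]{P} S. J. Patterson, \emph{The asymptotic distribution of exponential sums, II}, Experiment. Math. \textbf{14} (2005), 87--98.

\bibitem[Sh]{Sh} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. \textbf{313} (1980).

\bibitem[St]{St} R. S. Steiner, \emph{Kloosterman sums do not correlate with periodic functions}, arXiv:2302.06409.

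\end{thebibliography}

\end{document}
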